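\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\n}{\mathbf n}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{The Critical Window of the High-Dimensional Ising Model\\ with Free Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

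\begin{document}
\maketitle

\begin{abstract}
We study the nearest-neighbour Ising model with free boundary conditions on $\Z^d\cap L\Omega$, where $d\ge5$ and $\Omega$ is a bounded Lipschitz domain. We show that the model orders in a window of width $L^{-d/2}$, whose centre exceeds the critical point of $\Z^d$ by the much larger amount $\Theta(L^{-2})$. Throughout this window the total spin, divided by $L^{3d/4}$, converges with all its moments to the quartic law of the Curie--Weiss model. For $d\ge5$ this proves the shifted critical point, limit law and universal profile conjectured by Liu, Panis and Slade. We also determine the role of the domain: the spin field converges to a random multiple of the principal Dirichlet eigenfunction, and the shift is proportional to the principal eigenvalue. The proof adapts the fixed point method that Deb and Mukherjee developed for graphs of large degree, and needs no small parameter.
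\end{abstract}

\section{Introduction}

The Ising model on a finite set $\Lambda\subset\Z^d$, with free boundary conditions and inverse temperature $\beta>0$, is the probability mass function on $\{-1,1\}^\Lambda$ given by
\begin{equation}\label{eq:model}
\mathbb P_\beta(\sigma):=\frac{e^{\beta H(\sigma)}}{Z_\Lambda(\beta)},\qquad H(\sigma):=\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\sigma_x\sigma_y .
\end{equation}
We write $\av{\cdot}_\beta$ for its expectation and $\beta_c$ for the critical point of $\Z^d$. Throughout, $d\ge5$ and $\Lambda=\Z^d\cap L\Omega$, where $\Omega\subset\R^d$ is bounded, open, connected and Lipschitz. Our interest is in the total spin and its rescaling,
\[
S:=\sum_{x\in\Lambda}\sigma_x,\qquad X:=L^{-3d/4}S .
\]

On a torus, Br\'ezin and Zinn-Justin \cite{BZ} predicted that $X$ has the quartic limit law of the Curie--Weiss model when $\beta-\beta_c=O(L^{-d/2})$. Free boundary conditions behave differently. At $\beta_c$ the susceptibility of a box is only of order $L^2$ \cite{CJN21,DP}, and the fluctuations are Gaussian \cite{A82}. Rudnick, Gaspari and Privman \cite{RGP} argued that the transition of the box is shifted by much more than its width. The behaviour at this shifted point has since been the subject of a long numerical debate, see e.g.\ \cite{BKW,WY,LM}. Liu, Panis and Slade \cite[Conjecture 1.6]{LPS} made the prediction precise. They conjectured that there is an effective critical point $\beta_c+\Theta(L^{-2})$, around which the whole Curie--Weiss window reappears on the scale $L^{-d/2}$.

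The closest rigorous result is due to Michta, Park and Slade \cite{MPS}, who proved this picture for the weakly coupled \emph{hierarchical} $|\varphi|^4$ model. With periodic boundary conditions, Park \cite{Park} treated the weakly coupled $|\varphi|^4$ model, and \cite{LPS} proved a plateau and non-Gaussianity for the Ising model slightly below $\beta_c$. We know of no earlier result that locates the window of \eqref{eq:model}. The difficulty is that the window lies in the ordered phase of $\Z^d$, and the finite system has neither translation invariance nor an infrared bound.

In this paper we prove the conjectured shift and limit law for every $d\ge5$. The strategy comes from Deb and Mukherjee \cite{DM}, who obtained Curie--Weiss fluctuations on nearly regular graphs of large degree. Section \ref{sec:overview} explains how we carry it over to a lattice of bounded degree.

\subsection{Main results}

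\begin{definition}
(i) We write $x_L\lesssim y_L$ if $x_L$ is at most a constant multiple of $y_L$, with a constant free of $L$. We write $x_L\asymp y_L$ if also $y_L\lesssim x_L$, and $x_L\ll y_L$ if $x_L/y_L\to0$.

(ii) Let $\lambda_\Omega$ be the smallest Dirichlet eigenvalue of $-\Delta$ on $\Omega$. Let $\psi\ge0$ be its eigenfunction, normalized by $\int\psi=1$. Extended by zero, $\psi$ is continuous on $\R^d$. Set $\psi_L(x):=\psi(x/L)$.

(iii) Let $\chi_\infty(\beta)$ be the susceptibility of $\Z^d$. By a theorem of Panis \cite{Pan}, there is $a=a(d)\in(0,\infty)$ such that
\begin{equation}\label{eq:a}
\chi_\infty(\beta)^{-1}\sim a(\beta_c-\beta)\qquad\text{as }\beta\uparrow\beta_c .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge5$. There is $b=b(d)\in(0,\infty)$ with the following property. For every $\Omega$ there is a sequence $\beta_{c,L}=\beta_{c,L}(\Omega)$ with
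\[
\beta_{c,L}-\beta_c\asymp L^{-2}
\]
such that, for every $s\in\R$ and $\beta=\beta_{c,L}+sL^{-d/2}$, the variable $X$ converges in distribution, with all its moments, to a variable $W_s$ with density proportional to
\[
\exp\Big(\frac{as}{2}\|\psi\|_2^2\,x^2-\frac b{24}\|\psi\|_4^4\,x^4\Big).
\]
\end{theorem}

Our second result describes how the magnetization is spread over the domain, and how the shift depends on the domain.

\begin{theorem}\label{thm:field}
(a) In the setting of Theorem \ref{thm:main}, for $\zeta\in C(\overline\Omega)$ put $X(\zeta):=L^{-3d/4}\sum_x\zeta(x/L)\sigma_x$. Then $X(\zeta)-X\int\zeta\psi\to0$ in mean square. In particular,
\[
\av{X(\zeta)X(\zeta')}_\beta\to\mathbb E[W_s^2]\int\zeta\psi\int\zeta'\psi .
\]
(b) For any two domains, $\big(\beta_{c,L}(\Omega)-\beta_c\big)/\big(\beta_{c,L}(\Omega')-\beta_c\big)\to\lambda_\Omega/\lambda_{\Omega'}$.
\end{theorem}

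\begin{remark}
For $d\ge5$, Theorem \ref{thm:main} gives the shift, the limit law, the susceptibility profile and the renormalized coupling constant of \cite[Conjecture 1.6]{LPS}, with amplitudes that depend on the domain. Read literally, the conjecture also predicts a flat plateau for the two-point function. Theorem \ref{thm:field}(a) shows that the plateau has the shape $\psi\otimes\psi$ instead. We prove this only after integration against test functions. We do not treat $d=4$, which the conjecture includes, and we do not prove that $L^2(\beta_{c,L}-\beta_c)$ converges.
\end{remark}

\subsection{Proof overview}\label{sec:overview}

The critical case in \cite{DM} rests on an approximate fixed point equation $m\approx A_Nm$ for the local fields, where $A_N$ is the coupling matrix. Iterating the equation turns averaged bounds into uniform ones, and the spectral gap aligns $m$ with the top eigenvector. The model is compared with the Curie--Weiss model by splitting that eigenvector off the Hamiltonian.

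The adjacency matrix of $\Lambda$ cannot play the role of $A_N$, since its rows are not spread out and its gap tends to zero. We instead regard $\beta$ as a small perturbation of the subcritical value $\beta_0=\beta_c-KL^{-2}$, and take the covariance matrix $G_0$ at $\beta_0$ as the coupling matrix. In a small external field, the magnetization $m(x)=\av{\sigma_x}$ then satisfies
\begin{equation}\label{eq:heur}
m\approx a(\beta-\beta_0)\,G_0\,m .
\end{equation}
The rows of this matrix are spread over order $L^d$ sites. Iterating a one-sided form of \eqref{eq:heur} gives a uniform bound, which replaces the infrared bound. The two-sided form becomes the Dirichlet eigenvalue problem as $K\to\infty$. This determines both the shift and the profile $\psi$.

Equation \eqref{eq:heur} still holds, at every site, after a sparse set of sites is deleted. Deleting clusters of random currents, we deduce that $H$ and the Curie--Weiss Hamiltonian $\frac a2\|\psi\|_2^2L^{-d}S^2$ have asymptotically the same covariance with $S$. Moving $\beta$ within the window therefore tilts the law of $X$ by a Gaussian factor. In place of Stein's method, which is used in \cite{DM}, we finish with Newman's classification \cite{N76} of the measures all of whose Gaussian tilts have the Lee--Yang property. Estimates on the fourth and sixth cumulants single out the quartic law.

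Three further ideas are borrowed. The one-sided form of \eqref{eq:heur} is the inequality used by Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Our local limit lemma adapts the mixing argument of Aizenman and Duminil-Copin \cite{ADC}. The interpretation of $a$ as a non-intersection probability is due to Panis \cite{Pan}.

\subsection{Examples}

\begin{enumerate}
\item[(a)] \textbf{The cube.} For $\Omega=(0,1)^d$ we have $\psi(y)=\prod_i\frac\pi2\sin(\pi y_i)$. Hence $\|\psi\|_2^2=(\pi^2/8)^d$ and $\|\psi\|_4^4=(3\pi^4/128)^d$. The susceptibility in the window is asymptotic to $L^{d/2}\,\mathbb E[W_s^2]$.
\item[(b)] \textbf{A universal ratio.} For every $\Omega$, at $\beta_{c,L}$,
\[
3-\frac{\av{S^4}}{\av{S^2}^2}\to3-4\Big(\frac{\Gamma(5/4)}{\Gamma(3/4)}\Big)^2=0.811\ldots
\]
\item[(c)] \textbf{The ball.} By Theorem \ref{thm:field}(b) and the Faber--Krahn inequality, the ball has asymptotically the smallest shift among domains of a given volume.
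\end{enumerate}

\section{Main technical lemmas}

Let $|x|$ be the sup norm, $\rho(x):=(1+|x|)^{2-d}$ and $Jf(u):=\frac1{2d}\sum_{v\sim u}f(v)$. We may add a term $\sum_xh_x\sigma_x$, with $h_x\ge0$, to the exponent in \eqref{eq:model}. We write
\[
G(x,y):=\av{\sigma_x\sigma_y},\qquad m(x):=\av{\sigma_x},
\]
and $\chi(x):=\sum_yG(x,y)$ in zero field. A superscript $C$ means that the sites of $C$ are deleted from $\Lambda$. All such functions are set to zero off $\Lambda\setminus C$. The quantity
\[
\chi_L:=L^{-d}\av{S^2}_\beta=L^{d/2}\av{X^2}_\beta
\]
always refers to zero field and no deletion. Covariances are written $\av{\cdot\,;\cdot}$, and zero-field cumulants $\kappa_k$. The first lemma is the uniform bound.

\begin{lemma}\label{lem:unif}
Suppose $0\le\beta-\beta_c\le TL^{-2}$. In zero field, with constants depending only on $T$ and $\Omega$,
\[
\chi_L\gtrsim L^2,\qquad\max_x\chi(x)\lesssim\chi_L,\qquad G(x,y)\lesssim\rho(x-y)+L^{-d}\chi_L .
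\]
\end{lemma}

\begin{definition}
A choice of $\beta$, $h>0$, $(h_x)$ and $C\subset\Lambda$, for each $L$ in some sequence tending to infinity, is \emph{admissible} if
\[
0\le\beta-\beta_c\lesssim L^{-2},\qquad\chi_L\lesssim L^{d/2},\qquad0\le h_x\le h\lesssim L^{-3d/4},\qquad|C|\le L^{d/2+1/4}.
\]
We then put $\bar m:=h\chi_L$. For a fixed integer $K\ge1$ we put $\beta_0:=\beta_c-KL^{-2}$ and $\delta:=\beta-\beta_0$. We write $G_0$ for the zero-field two-point function of $\Lambda$ at $\beta_0$.
\end{definition}

A limit that holds along all admissible sequences is uniform in the parameters. Since $h$ may decay arbitrarily fast, statements about $m^C/h$ also apply to the zero-field response $\sum_yG^C(\cdot,y)h_y/h$, and in particular to $\chi^C$. The next lemma is the fixed point equation, and the one after it solves this equation.

\begin{lemma}\label{lem:fix}
Along an admissible sequence, uniformly in $x$,
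\[
-o(\bar m)\le m^C(x)-a\delta\,(G_0^CJm^C)(x)\le O(hL^2)+o(\bar m).
\]
\end{lemma}

\begin{lemma}\label{lem:prof}
(a) There is $T_0=T_0(\Omega)\in(0,\infty)$ such that $\limsup L^2(\beta-\beta_c)\le T_0$ along every admissible sequence.

(b) Along an admissible sequence with $\chi_L\gg L^2$,
\[
L^{-d}\sum_x\big|m^C(x)-\mu(C)\psi_L(x)\big|=o(\bar m),\qquad\text{where }\mu(C):=L^{-d}\sum_xm^C(x).
\]
(c) There is $c=c(d)>0$ with the following property. Every sequence $L\to\infty$ has a subsequence, and a number $D\in[c,1/c]$, along which $L^2(\beta-\beta_c)\to D\lambda_\Omega$ for every $\Omega$ and every admissible $\beta$ with $\chi_L\gg L^2$.
\end{lemma}

The last two lemmas give the comparison with the Curie--Weiss Hamiltonian, and the cumulant estimates.

\begin{lemma}\label{lem:energy}
Put $a_\Omega:=\frac a2\|\psi\|_2^2$. Along an admissible sequence with $h_x\equiv h$ and $C=\emptyset$,
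\[
\av{H;S}=a_\Omega L^{-d}\av{S^2;S}+o(L^{5d/4}).
\]
\end{lemma}

\begin{lemma}\label{lem:cum}
(a) In the setting of Lemma \ref{lem:unif}, $|\kappa_4(X)|\lesssim\kappa_2(X)^4$ and $\kappa_6(X)\lesssim\kappa_2(X)^7$.

(b) There is $b=b(d)\in(0,\infty)$ such that $\kappa_4(X)/\kappa_2(X)^4\to-b\|\psi\|_4^4$ along every admissible sequence with $L^2\ll\chi_L\ll L^{d/2}$.
\end{lemma}

Lemmas \ref{lem:unif}--\ref{lem:prof} are proved in Section \ref{sec:fix}, and Lemmas \ref{lem:energy} and \ref{lem:cum} in Section \ref{sec:energy}.

\section{Proof of main results}

By the Lee--Yang theorem, $z\mapsto\av{e^{zX}}_\beta$ has only imaginary zeros. Consequently \cite{N75},
\begin{equation}\label{eq:subg}
|\av{e^{zX}}_\beta|\le\exp\big(|z|^2\av{X^2}_\beta/2\big),\qquad z\in\mathbb C.
\end{equation}
We also need the following result.

\begin{prop}[Newman \cite{N76}]\label{prop:newman}
Let $\pi$ be an even probability measure such that $\int e^{zx-tx^2}d\pi(x)$ has only imaginary zeros for every $t>0$. Then either $\pi=\frac12(\delta_{x_0}+\delta_{-x_0})$, or $\pi$ has a density proportional to
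\[
x^{2n}e^{-\alpha x^4+\gamma x^2}\prod_j(1+x^2/r_j^2)e^{-x^2/r_j^2}.
\]
Here $n\ge0$ is an integer, $\alpha\ge0$, $\gamma\in\R$, and the possibly empty family $r_j>0$ satisfies $\sum_jr_j^{-4}<\infty$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: locating the window.} The function $\av{X^2}_\beta$ is continuous and increasing in $\beta$. It is $O(L^{2-d/2})$ at $\beta_c$ by the infrared bound, and its limit as $\beta\to\infty$ is of order $L^{d/2}$. So, given $\eta>0$, for large $L$ there is $\beta_L>\beta_c$ with $\av{X^2}_{\beta_L}=\eta$.

The sequence $\min(\beta_L,\beta_c+2T_0L^{-2})$ is admissible. Lemma \ref{lem:prof}(a) therefore gives $\limsup L^2(\beta_L-\beta_c)\le T_0$, and part (c) gives $\beta_L-\beta_c\asymp L^{-2}$. Since $T_0$ does not depend on $\eta$, Lemma \ref{lem:cum}(a) lets us fix $\eta$ so small that
\begin{equation}\label{eq:small}
|\kappa_4(X)|\le\kappa_2(X)^2\qquad\text{at }\beta_L .
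\end{equation}

\emph{Step 2: changing $\beta$ is a Gaussian tilt.} Let $M_L(s,z):=\av{e^{zX}}$ at $\beta=\beta_L+sL^{-d/2}$. Fix $s_1>0$ and $\eta'>\eta$. Let $s_L\ge0$ be the largest $s\le s_1$ at which $\av{X^2}\le\eta'$. For $z>0$ and $h=zL^{-3d/4}$ we have $\partial_s\partial_z\log M_L=L^{-5d/4}\av{H;S}$. Integrating Lemma \ref{lem:energy} over $z$ gives
\begin{equation}\label{eq:heat}
\partial_sM_L=a_\Omega\big(\partial_z^2M_L-\av{X^2}_\beta M_L\big)+o(1),
\end{equation}
uniformly for bounded real $z$ and bounded $s\le s_L$.

By \eqref{eq:subg} and \eqref{eq:heat}, we may pass to a subsequence along which $s_L\to s_*$ and $M_L(s\wedge s_L,z)$ converges locally uniformly. For $s\le s_*$ the limit is the Laplace transform of an even sub-Gaussian law $\pi_s$, and all moments converge. By Hurwitz's theorem this transform has only imaginary zeros.

Comparing Taylor coefficients in the integrated form of \eqref{eq:heat}, the moments $\mu_k(s)$ of $\pi_s$ satisfy $\mu_{2k}'=a_\Omega(\mu_{2k+2}-\mu_2\mu_{2k})$. Hence $\Phi(s):=\exp(a_\Omega\int_0^s\mu_2)$ satisfies
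\[
\Phi^{(k)}=a_\Omega^k\,\mu_{2k}\,\Phi\ge0\qquad\text{on }(-\infty,s_*].
\]
By Bernstein's theorem, $\Phi(s)=\int e^{a_\Omega sx^2}d\pi(x)$ for an even probability measure $\pi$. Since $\pi_s$ is determined by its moments,
\begin{equation}\label{eq:tilt}
d\pi_s\propto e^{a_\Omega sx^2}d\pi_0\qquad\text{for }s\le s_* .
\end{equation}

\emph{Step 3: identifying the limit.} By \eqref{eq:tilt}, Proposition \ref{prop:newman} applies to $\pi_0$. A two-point law has $\kappa_4=-2\kappa_2^2$, which \eqref{eq:small} excludes. So for very negative $s$ the density of $\pi_s$ is proportional to $x^{2n}\exp(-\frac{x^2}{2v}+V(x))$, where $v\to0$ as $s\to-\infty$. Here $V\le0$, and for some $\alpha'$,
\[
V(x)=-\alpha'x^4+\tfrac13\Big(\sum_jr_j^{-6}\Big)x^6+O(x^8).
\]
As $v\to0$ we have $\kappa_2\to0$ and $\mu_4/\mu_2^2\to(2n+3)/(2n+1)$. Lemma \ref{lem:cum}(a) forces this ratio to tend to $3$, so $n=0$. Expanding around the Gaussian density now gives
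\[
\kappa_2\sim v,\qquad\kappa_4=-24\alpha'v^4+O(v^5),\qquad\kappa_6=240\Big(\sum_jr_j^{-6}\Big)v^6+O(v^7).
\]
Since $\kappa_6\lesssim\kappa_2^7$, the family $(r_j)$ is empty, and $\alpha'=\alpha$. Apply Lemma \ref{lem:cum}(b) with $s$ tending to $-\infty$ sufficiently slowly in $L$. This gives $\alpha=b\|\psi\|_4^4/24>0$.

\emph{Step 4: conclusion.} We have shown that $\pi_0$ has density proportional to $e^{-\alpha x^4+\gamma x^2}$. Its variance is $\eta$ and is strictly increasing in $\gamma$. So $\gamma$ does not depend on the subsequence, on $s_1$ or on $\eta'$. Choose $\eta'$ larger than the variance of the right side of \eqref{eq:tilt} at $s_1$. If $s_L<s_1$ along a subsequence, then $\pi_{s_*}$ would have variance $\eta'$, which is impossible. Hence the law of $X$ converges to the right side of \eqref{eq:tilt} for every real $s$. The theorem follows with $\beta_{c,L}:=\beta_L-(\gamma/a_\Omega)L^{-d/2}$.\qed

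\subsection{Proof of Theorem \ref{thm:field}}

By Theorem \ref{thm:main}, $\beta$ is admissible and $\chi_L\asymp L^{d/2}$. Part (b) then follows from Lemma \ref{lem:prof}(c). For part (a) we may assume $0\le\zeta\le1$. Lemma \ref{lem:prof}(b), with $h_x=h\zeta(x/L)$ and $h\to0$, gives
\[
\av{X(\zeta)X(\zeta')}=\av{X(\zeta)X}\int\zeta'\psi+o(1).
\]
Using this for the pairs $(\zeta,\zeta)$ and $(1,\zeta)$ shows that $\av{(X(\zeta)-X\int\zeta\psi)^2}\to0$.\qed

\section{Proofs of Lemmas \ref{lem:unif}, \ref{lem:fix} and \ref{lem:prof}}\label{sec:fix}

We use random currents \cite{A82}. A field is treated as a coupling to a ghost site $\g$, so that $m(x)=G(x,\g)$. On a finite graph with couplings $\beta_e\ge0$, a current $\n$ gives each edge a nonnegative integer and has weight $\prod_e\beta_e^{\n_e}/\n_e!$. Its sources are the sites of odd degree.

Let $\W^A$ be the restriction of this weight to the currents with sources $A$, divided by the total weight of the sourceless currents. Lists of sources are read modulo 2. The mass of $\W^A$ is $\av{\sigma_A}$, and $\bP^A$ denotes the normalized measure. For $\varphi\ge0$ we put $\W^{v\varphi}:=\sum_x\varphi(x)\W^{vx}$, and $\one$ denotes the indicator of the lattice sites.

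Under $\W^{A,B}:=\W^A\otimes\W^B$, connections and clusters $\cC(u)$ refer to $\n_1+\n_2$. We write $\cC_R(u)$ for the cluster of $u$ within the box $B_R(u)$ of radius $R$. We often \emph{condition on a cluster}: given the cluster and its currents, the remaining currents are those of the graph with the cluster deleted.

We use the Griffiths and GHS inequalities and the following known facts. The first four hold on any finite ferromagnetic graph.

\begin{enumerate}
\item[(F1)] \emph{Switching} \cite{A82,ADS}. Suppose the two currents live on graphs that share a subgraph, with equal couplings there. On the event that $x\lr y$ in this subgraph, $\n_1+\n_2$ has the same measure under $\W^{A,B}$ and $\W^{Axy,Bxy}$.
\item[(F2)] For two currents on the same graph, $\W^{xu,\emptyset}(y\in\cC(x))=G(x,y)G(y,u)$. Moreover \cite[Proposition A.3]{ADC},
\[
\W^{xu,\emptyset}(y,z\in\cC(x))\le G(x,y)G(y,z)G(z,u)+G(x,z)G(z,y)G(y,u).
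\]
\item[(F3)] \emph{Backbone} \cite{A82,ABF}. A current with sources $xu$ contains a path $\omega$ from $x$ to $u$, found by inspecting only edges incident to $\omega$. Given $\omega$, the current on the uninspected edges is a sourceless current on those edges. The $\W^{xu}$-weight of the event that $\omega$ visits $y$ and then $z$ is at most $G(x,y)G(y,z)G(z,u)$.
\item[(F4)] The zero-field Ursell functions satisfy \cite{A82}
\[
-u_4(x_1,x_2,x_3,x_4)=2\W^{x_1x_2,x_3x_4}(x_1\lr x_3)\le2\sum_y\prod_{i=1}^4G(x_i,y).
\]
Also $u_6\ge0$ \cite{Sh} and $\partial u_4/\partial\beta_e\le0$ \cite{CJN23}.
\item[(F5)] For $\beta\le\beta_c$, the two-point function $\tau_\beta(x)$ of $\Z^d$ is nonincreasing in each $|x_i|$ \cite{MMS}. It satisfies $\tau_\beta(x)\lesssim\rho(x)e^{-c\sqrt{\beta_c-\beta}\,|x|}$, and $\tau:=\tau_{\beta_c}\asymp\rho$ \cite{DP}. The Gibbs state at $\beta_c$ is unique \cite{AF,ADS}.
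\item[(F6)] On $\Z^d$, as $|x|\to\infty$ and $\beta\to\beta_c$ with $\beta\le\beta_c$, the measure $\bP_\beta^{vx}$ converges locally to a measure $\bP^{v\infty}$. For $v\sim0$ we have $a=2d\,(\bP^{0\infty}\otimes\bP^{v\infty})(0\nlr v)$. Both statements are from \cite{Pan}.
\end{enumerate}

Since $u_4\le0$, we have $\partial G(v,x)/\partial\beta_{pq}\le G(v,p)G(q,x)+G(v,q)G(p,x)$. Let $f=m$, or let $f=G\varphi$ in zero field. Suppose that $G(x,y)\lesssim\Gamma(x-y)$, where $\Gamma$ is $\rho$ plus a constant. Turning off couplings one at a time gives
\begin{equation}\label{eq:del}
0\le f^C(v)-f^{C'}(v)\lesssim\|f\|_\infty\sum_{y\in C'\setminus C}\Gamma(v-y)\qquad\text{for }C\subset C'.
\end{equation}

We need three more lemmas, whose proofs are deferred to Section \ref{sec:supp}. From now on $\bP^\emptyset$ is the sourceless critical current on $\Z^d$. For finite $C\subset\Z^d$, let $E_C$ be the event that the current vanishes on all edges meeting $C$. Put
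\[
\vartheta(C):=\frac{\bP^{0\infty}(E_C)}{\bP^\emptyset(E_C)},\qquad\Theta_R(u):=\sum_{v\sim u}\vartheta(\cC_R(u)-v),\qquad a_R:=(\bE^\emptyset\otimes\bE^{0\infty})\,\Theta_R(0).
\]
As $\vartheta(C)=\lim_{|x|\to\infty}\tau^C(0,x)/\tau(x)$, the function $\vartheta$ takes values in $[0,1]$ and decreases in $C$. Hence $a_R$ decreases in $R$.

Call a sequence of functions $f\ge0$ on $\Lambda$ \emph{diffuse} if $\sum_vf(v)\lesssim1$, and $\sum_{v\in B}f(v)\to0$ whenever $|B|\ll L^d$. Examples are $O(L^{-d})$ and $O(L^{-2}\rho(x-\cdot))$. We write $o_R(1)$ for a quantity whose absolute value has $\lim_{R\to\infty}\limsup_{L\to\infty}$ equal to zero.

\begin{lemma}\label{lem:local}
Delete $o(L^d)$ sites from $\Lambda$, and let $\beta\to\beta_c$ and $\max_xh_x\to0$. Suppose that the mass $f(v)$ of $\W^{v\varphi}$ is diffuse, and fix $R$.

(a) Let $\epsilon(v)$ be the total variation distance, on the edges of $B_R(v)$, between $\W^{v\varphi}/f(v)$ and $\bP^{v\infty}$. Then $\sum_vf(v)\epsilon(v)\to0$. The corresponding distance between $\W^\emptyset$ and $\bP^\emptyset$ tends to zero, uniformly outside a set of $o(L^d)$ sites $v$.

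(b) If the field is zero, or if $\varphi$ is supported at $\g$, then $\sum_v|f^{v+C}(v)-\vartheta(C)f(v)|\to0$ for each fixed finite $C$.
\end{lemma}

\begin{lemma}\label{lem:iic}
(a) Let $U_R(y)$ be the event that $y\notin\cC_R(0)$ and that $y$ is connected to $\partial B_R(0)$. Under both $\bP^\emptyset\otimes\bP^{0\infty}$ and $\bP^{0\infty}\otimes\bP^{0\infty}$, its probability tends to zero as $R\to\infty$.

(b) We have $a_R\ge a$ for every $R$.
\end{lemma}

\begin{lemma}\label{lem:bdry}
For $\beta<\beta_c$, the zero-field model on $B_r(0)$ satisfies
\[
\chi_\infty(\beta)-\chi(0)\le(2d+1)\sum_{|y|\ge r}\tau_\beta(y).
\]
\end{lemma}

In the next two proofs we use the following \emph{split model}. Replace each lattice edge by a base edge of coupling $\beta_0$ and a parallel extra edge of coupling $\delta=\beta-\beta_0$. The current $\n_1$ lives on all edges, including ghost edges, and $\n_2$ lives on the base edges only. Clusters are formed with base edges only. Given $x$, put $\cC:=\cC(x)$. Let $N$ be the total current on the extra and ghost edges with exactly one endpoint in $\cC$.

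\begin{proof}[Proof of Lemma \ref{lem:unif}]
Apply Lemma \ref{lem:bdry} at $\beta_c-KL^{-2}$ with $K$ large. By (F5), \eqref{eq:a} and the Griffiths inequality, $\chi(x)\gtrsim L^2$ whenever $x/L$ lies in a compact subset of $\Omega$. Hence $\chi_L\gtrsim L^2$.

Now use the split model in zero field, with $\beta_0=\beta_c$. Under $\W^{xy,\emptyset}$, either $y\in\cC$ or $N\ge1$. The first event has weight $G_0(x,y)$ by (F1). To compute the integral of $N$, remove one unit of current from an extra edge $uv$ with $u\in\cC$ and $v\notin\cC$, and switch the sources $xu$. This gives
\begin{equation}\label{eq:N}
\W^{xy,\emptyset}(N)=\delta\sum_u\sum_{v\sim u}\W^{vy,xu}(v\notin\cC).
\end{equation}
Thus $G\le G_0+PG$ entrywise, where $P:=2d\delta\,G_0J$ satisfies $P(x,y)\lesssim L^{-2}\rho(x-y)$.

Since $\Lambda$ has diameter $O(L)$, we have $P^kG_0(x,y)\lesssim\rho(x-y)$ for each fixed $k$, and $P^d(x,y)\lesssim L^{-d}$. Iterating $d$ times yields
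\[
G(x,y)\lesssim\rho(x-y)+L^{-d}\chi(y).
\]
Summing over $y$ gives $\chi(x)\lesssim L^2+\chi_L\lesssim\chi_L$, and the bound on $G$ follows.
\end{proof}

By Lemma \ref{lem:unif} and GHS, every admissible sequence satisfies
\begin{equation}\label{eq:Gamma}
m\lesssim\bar m\lesssim L^{-d/4},\qquad G(x,y)\lesssim\Gamma(x-y),\qquad\text{where }\Gamma:=\rho+L^{-d/2}.
\end{equation}
Since $d>4$, for sites of norm $O(L)$ we have
\begin{equation}\label{eq:conv}
\sum_{|z|>r}(\rho\Gamma)(z)\lesssim r^{4-d}+L^{2-d/2},\qquad\sum_z\rho(w-z)(\rho\Gamma)(z)\lesssim\rho(w).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:fix}]
We work in the split model on $\Lambda\setminus C$, and drop $C$ from the notation. Put $Q:=\delta(G_0Jm)(x)\lesssim\bar m$. Under $\W^{x\g,\emptyset}$ the number $N$ is odd, so $1\{N=1\}\le1\le N$. Arguing as for \eqref{eq:N}, we get
\[
\Sigma_-\le m(x)\le\Sigma_++h\sum_uG_0(x,u),
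\]
where
\[
\Sigma_+:=\delta\sum_u\sum_{v\sim u}\W^{v\g,xu}(v\notin\cC),\qquad\Sigma_-:=\delta\sum_u\sum_{v\sim u}\W^{v\g,xu}(v\notin\cC,\ N=0).
\]

\emph{Upper bound.} We bound $\Sigma_+$ using the local event $\{v\notin\cC_R(u)\}$. The functions $\delta G_0(x,\cdot)$ and $L^{-d}m/\bar m$ are diffuse, so Lemma \ref{lem:local}(a) applies to both currents. For the first current, it says that $m(v)\epsilon(v)=o(\bar m)$ outside a set of $o(L^d)$ sites. Such a set has vanishing mass under $\delta G_0(x,\cdot)$. Each unit of $\n_1$ on a lattice edge is extra with probability $\delta/\beta\to0$, so the splitting does not change the local limit. Letting $R\to\infty$ and using (F6), we obtain
\begin{equation}\label{eq:up}
\Sigma_+\le aQ+o(\bar m).
\end{equation}

\emph{Lower bound.} When $N=0$, no current leaves $\cC$. Conditioning on $\cC$ gives
\[
\W^{v\g,xu}(v\notin\cC,\ N=0)=\W^{\emptyset,xu}\big(m^\cC(v);\,N=0\big).
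\]
By \eqref{eq:del}, therefore,
\begin{equation}\label{eq:low}
\Sigma_-\ge\delta\sum_u\sum_{v\sim u}\W^{\emptyset,xu}\big(m^{\cC_R(u)}(v)\big)-O(\bar m)(E_1+E_2),
\end{equation}
where
\[
E_1:=\delta\sum_u\W^{\emptyset,xu}(N),\qquad E_2:=\delta\sum_{u,y}\Gamma(u-y)\,\W^{\emptyset,xu}\big(y\in\cC\setminus\cC_R(u)\big).
\]
The set $\cC_R(u)-v$ takes finitely many values. Apply Lemma \ref{lem:local}(b) to $m$, and then Lemma \ref{lem:local}(a) to $\W^{\emptyset,xu}$. With lattice symmetry, this shows that the first term of \eqref{eq:low} is $a_RQ+o(\bar m)$.

To bound the errors, condition on the backbone $\omega$ of $\n_2$. Let $\hat\omega$ be the set of sites within distance one of $\omega$. If $y\in\cC$, then $y$ is connected to some $z\in\hat\omega$ by uninspected base edges. If $\n_1$ has sources $B$, then (F1) bounds the conditional weight of this event by
\begin{equation}\label{eq:bb}
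\sum_{z\in\hat\omega}G_0(y,z)\av{\sigma_B\sigma_y\sigma_z}.
\end{equation}
By (F3), $\W^{xu}(z\in\hat\omega)\lesssim\rho(x-z)\rho(z-u)$.

Take $B=\emptyset$ in \eqref{eq:bb}. By \eqref{eq:conv}, the terms of $E_2$ with $|u-y|>r$ contribute at most a constant times
\[
L^{-2}\sum_z\rho(x-z)\sum_{|u-y|>r}\rho(z-u)\,\Gamma(u-y)\,(\rho\Gamma)(y-z)\lesssim r^{4-d}+o(1).
\]
If $|u-y|\le r<R$, then $y\in\cC\setminus\cC_R(u)$ implies the translate of $U_R(y-u)$. These terms contribute $o_R(1)$, by Lemmas \ref{lem:local}(a) and \ref{lem:iic}(a). Hence $E_2=o_R(1)$.

For $E_1$, removing a unit of current gives
\[
\W^{\emptyset,xu}(N)=\sum_yh_y\W^{y\g,xu}(y\in\cC)+\delta\sum_y\sum_{y'\sim y}\W^{yy',xu}(y\in\cC,\ y'\notin\cC).
\]
By \eqref{eq:bb}, the first sum contributes $O(h\bar mL^4)=O(L^{4-d})$ to $E_1$.

Let $\epsilon_L$ be the maximum, over $y\sim y'$, of the $\W^{yy'}$-weight of the event that $\n_1$ alone does not join $y$ to $y'$ by base edges. On this event the backbone of $\n_1$ visits $\g$, reaches $\partial B_r(y)$, or uses an extra edge in $B_r(y)$. By (F3) and \eqref{eq:Gamma}, $\epsilon_L\lesssim r^{3-d}+o(1)$ for each fixed $r$. So $\epsilon_L\to0$.

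Given $\omega$, each term of the second sum is bounded both by $\epsilon_L$ and by \eqref{eq:bb}. Its contribution to $E_1$ is thus at most a constant times
\[
L^{-4}\sum_{z,u}\rho(x-z)\rho(z-u)\sum_y\min\{\epsilon_L,(\rho\Gamma)(y-z)\}.
\]
This tends to zero by \eqref{eq:conv}. We have shown that
\begin{equation}\label{eq:down}
\Sigma_-\ge a_RQ-o_R(1)\,\bar m .
\end{equation}
Since $a_R\ge a$, the lemma follows.
\end{proof}

We record a by-product. Take $\beta=\beta_c$, $C=\emptyset$, a very small uniform field, and $x/L$ in a compact subset of $\Omega$. For large $K$, Lemma \ref{lem:bdry} gives $Q\gtrsim\bar m$. Since $\Sigma_-\le\Sigma_+$, comparing \eqref{eq:up} with \eqref{eq:down} shows that
\begin{equation}\label{eq:aR}
\lim_{R\to\infty}a_R=a .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:prof}]
For each $K$, consider the probability densities $L^d\tau_{\beta_0}(\lfloor Ly\rfloor)/\chi_\infty(\beta_0)$ on $\R^d$. By (F5) and \eqref{eq:a}, they are bounded by a constant times $K|y|^{2-d}e^{-c\sqrt K|y|}$. By monotonicity in each coordinate, they are precompact in $L^1$. Pass to a subsequence along which they converge, for every $K$, to a density $p_K$.

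By lattice symmetry, $p_K$ is even and has covariance $(2D_K/K)\,\mathrm{Id}$. The pointwise bound shows that $D_K\in[c,1/c]$, and that the fourth moment is $O(K^{-2})$. Below, $K\to\infty$ along a sequence with $D_K\to D$. None of these choices involves $\Omega$.

Take an admissible sequence, and put $f_L(y):=m^C(\lfloor Ly\rfloor)/\bar m$. Along a further subsequence, $L^2(\beta-\beta_c)\to t\ge0$ and $f_L\to f$ weak-$*$ in $L^\infty$. The limit $f$ is nonnegative and vanishes off $\Omega$. By \eqref{eq:a}, $a\delta\chi_\infty(\beta_0)\to1+t/K$.

(a) Let $\zeta\ge0$ belong to $C_c^\infty(\Omega)$. Sum the lower bound of Lemma \ref{lem:fix} against $\zeta$, and replace $G_0^C$ by $\tau_{\beta_0}$. Lemma \ref{lem:bdry} controls the effect of $\partial\Omega$. The effect of $C$ is negligible, since \eqref{eq:del} gives $\sum_{x,y}(G_0-G_0^C)(x,y)\lesssim|C|L^4\ll L^{d+2}$. We obtain
\[
\int\zeta f\ge\Big(1+\frac tK\Big)\int f\,(p_K*\zeta)-O\big(e^{-c_\zeta\sqrt K}\big).
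\]
Since $K(p_K*\zeta-\zeta)\to D\Delta\zeta$ uniformly, it follows that
\begin{equation}\label{eq:super}
D\Delta f+tf\le0\qquad\text{as distributions on }\Omega .
\end{equation}
Take $C=\emptyset$ and a very small uniform field, so that $\int f=1$. Then $f$ is superharmonic and nonzero, hence positive almost everywhere in $\Omega$.

Let $(\lambda,\phi)$ be the principal Dirichlet eigenpair of a cube whose closure lies in $\Omega$. The function $\phi^3$, extended by zero, is $C^2$ and satisfies $-\Delta\phi^3\le3\lambda\phi^3$. Testing \eqref{eq:super} against it gives $t\le3\lambda/c=:T_0$.

(b) If $\chi_L\gg L^2$, then $hL^2=o(\bar m)$. Since $G_0^C(x,y)\le\tau_{\beta_0}(x-y)$, the upper bound of Lemma \ref{lem:fix} gives
\begin{equation}\label{eq:sub}
f_L\le(1+t/K)\,p_K*f+o(1)\qquad\text{uniformly on }\R^d .
\end{equation}
Hence $f\le(1+t/K)\,p_K*f$, which turns \eqref{eq:super} into an equality. Multiplying the same inequality by $f$ and integrating gives
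\[
\int K(1-\hat p_K)|\hat f|^2\le t\int|\hat f|^2 .
\]
By Fatou's lemma, $f\in H^1(\R^d)$. As $\Omega$ is Lipschitz, $f\in H_0^1(\Omega)$.

Thus either $f=0$, or $f$ is a nonnegative Dirichlet eigenfunction, in which case $t=D\lambda_\Omega$. In both cases $f=(\int f)\psi$, which is continuous. Letting $K\to\infty$ in \eqref{eq:sub} shows that $(f_L-f)_+\to0$ uniformly. Since also $\int f_L\to\int f$, we get $f_L\to f$ in $L^1$. This proves (b).

(c) Apply the last paragraph with $C=\emptyset$ and a very small uniform field, for which $f\ne0$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:energy} and \ref{lem:cum}}\label{sec:energy}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Both currents now have parameters $(\beta,h)$, and clusters may use ghost edges. By (F1), $\av{\sigma_u\sigma_v;\sigma_x}=\W^{uvx\g,\emptyset}(u\nlr v)$. On this event, one of $u,v$ is connected to $x$ and the other to $\g$. Switching once more gives $\av{\sigma_u\sigma_v;S}=T(u,v)+T(v,u)$, where
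\[
T(u,v):=\W^{v\g,u\one}(u\nlr\g).
\]
Consequently,
\begin{equation}\label{eq:T}
\av{H;S}=\sum_u\sum_{v\sim u}T(u,v),\qquad\av{S^2;S}=2\sum_{u,w}T(u,w).
\end{equation}
By \eqref{eq:Gamma}, the mass of $\W^{u\one}$ is $O(L^{d/2})$, so $T\lesssim L^{d/2}\bar m$. The lemma is therefore trivial if $\chi_L\ll L^{d/2}$. Passing to a subsequence, we may assume that $\chi_L\asymp L^{d/2}$.

Put $\cC:=\cC(u)$, and let $\cD$ be the set of lattice sites connected to $\g$. Conditioning on either cluster gives
\begin{equation}\label{eq:two}
T(u,v)=\W^{\emptyset,u\one}\big(m^\cC(v);\,\g\notin\cC\big)=\W^{v\g,\emptyset}\big(\chi^\cD(u)\big).
\end{equation}
By (F2),
\begin{equation}\label{eq:size}
\W^{\emptyset,u\one}(y\in\cC)\lesssim L^{d/2}\,\Gamma(u-y),\qquad\W^{v\g,\emptyset}(y\in\cD)\lesssim L^{-d/4}\,\Gamma(v-y).
\end{equation}
By Markov's inequality, clusters with more than $L^{d/2+1/4}$ sites contribute $o(L^{d/4})$ to \eqref{eq:two}. We may therefore apply Lemmas \ref{lem:fix} and \ref{lem:prof} with $\cC$ or $\cD$ deleted.

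\emph{Step 1: separating local and global factors.} Take $K=1$ and put $\ell^C:=a\delta\,G_0^C\psi_L\lesssim1$. Insert Lemma \ref{lem:prof}(b) into Lemma \ref{lem:fix}, using that $\delta G_0^C(v,\cdot)$ is diffuse. This gives
\begin{equation}\label{eq:fact}
m^C(v)=\mu(C)\,\ell^C(v)+o(\bar m),
\end{equation}
uniformly over all $v$ and all admissible $C$. The case $C=\emptyset$, $h\to0$ of \eqref{eq:fact}, together with Lemma \ref{lem:prof}(b), shows that $\sum_v|\ell^\emptyset(v)-\psi_L(v)|=o(L^d)$.

Substitute \eqref{eq:fact} into the first formula of \eqref{eq:two}. By \eqref{eq:del} at $\beta_0$, for $v\sim u$,
\[
0\le\ell^{\cC_R(u)}(v)-\ell^\cC(v)\lesssim\sum_{y\in\cC\setminus\cC_R(u)}\rho(u-y).
\]
Integrate this over $\{\g\notin\cC\}$ and sum over $u$. By \eqref{eq:size} and \eqref{eq:conv}, the terms with $|y-u|>r$ give $O(r^{4-d}+o(1))L^{3d/2}$. By Lemmas \ref{lem:local}(a) and \ref{lem:iic}(a), the other terms give $o_R(1)L^{3d/2}$.

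Next, Lemma \ref{lem:local}(b) at $\beta_0$ lets us replace $\ell^{\cC_R(u)}(v)$ by $\vartheta(\cC_R(u)-v)\psi_L(u)$. Since $\mu(\cC)\lesssim L^{-d/4}$, we conclude that
\begin{equation}\label{eq:step1}
\av{H;S}=\sum_u\psi_L(u)\,\W^{\emptyset,u\one}\big(\Theta_R(u)\,\mu(\cC);\,\g\notin\cC\big)+o_R(1)L^{5d/4}.
\end{equation}

\emph{Step 2: averaging the local factor.} Recall that $\mu(\cC)=L^{-d}\sum_wm^\cC(w)$, and note that $\Theta_R(u)$ depends only on the currents in $\cC$. Undo the conditioning on $\cC$ and condition on $\cD$, as in \eqref{eq:two}. The sum in \eqref{eq:step1} becomes
\[
L^{-d}\sum_w\W^{w\g,\emptyset}\Big(\sum_{u\notin\cD}\psi_L(u)\,\W_{\Lambda\setminus\cD}^{\emptyset,u\one}\big(\Theta_R(u)\big)\Big),
\]
where the inner currents live on $\Lambda\setminus\cD$ in zero field. By Lemma \ref{lem:local}(a), and then Lemma \ref{lem:prof}(b), the inner sum equals
\[
a_R\sum_u\psi_L(u)\chi^\cD(u)+o(L^{3d/2})=a_R\|\psi\|_2^2\sum_u\chi^\cD(u)+o(L^{3d/2}).
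\]
The second formula of \eqref{eq:two} now gives
\[
\av{H;S}=a_R\|\psi\|_2^2\,L^{-d}\sum_{u,w}T(u,w)+o_R(1)L^{5d/4}.
\]
The lemma follows from \eqref{eq:aR} and \eqref{eq:T}.
\end{proof}

For the next proof, let $\Delta_k(C)$ be the $k$th cumulant of the total spin on $\Lambda$ minus that on $\Lambda\setminus C$, in zero field. We use the identities
\begin{align}
\partial_{\beta_{pq}}\kappa_2(S)&=u_4(S,S,p,q)+2\chi(p)\chi(q),\label{eq:d2}\\
\partial_{\beta_{pq}}u_4(x_1,\dots,x_4)&=u_6(p,q,x_1,\dots,x_4)+\sum_{i=1}^4\big[G(p,x_i)u_4(q,x_{-i})+G(q,x_i)u_4(p,x_{-i})\big].\label{eq:d4}
\end{align}
Here an argument $S$ means a sum over that site, and $x_{-i}$ lists the other three sites. Turn off the couplings that meet $C$. By these identities, (F4) and Lemma \ref{lem:unif},
\begin{equation}\label{eq:Delta}
0\le\Delta_2(C)\lesssim|C|\chi_L^2,\qquad-\Delta_4(C)\lesssim|C|\chi_L^5 .
\end{equation}

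\begin{proof}[Proof of Lemma \ref{lem:cum}]
(a) By (F4), $|\kappa_4(S)|\lesssim L^d\chi_L^4$, which is the first claim.

For the second claim, use the split model with $\beta_0=\beta$ and a uniform field $h$. Then $N$ counts only ghost currents. Since $N$ is odd under $\W^{x\g,\emptyset}$, we have $3\le N+2\cdot1\{N=1\}$, with equality unless $N\ge5$. Removing a unit of current and conditioning on $\cC$ gives
\[
3m(x)\le h\chi(x)+2h\sum_u\W^{xu,\emptyset}\Big(\frac{\av{e^{hS}}^\cC}{\av{e^{hS}}}\Big),
\]
where all measures on the right are in zero field. For fixed $L$, the two sides are analytic in $h$ and differ by $O(h^5)$. Sum over $x$ and compare the coefficients of $h^5$:
\[
\frac{\kappa_6(S)}{40}\le\sum_{x,u}\W^{xu,\emptyset}\Big(\frac{\Delta_2(\cC)^2}4-\frac{\Delta_4(\cC)}{12}\Big).
\]
By (F2), $\sum_u\W^{xu,\emptyset}(|\cC|^k)\lesssim\chi_L^{k+1}$ for $k=1,2$. Hence \eqref{eq:Delta} gives $\kappa_6(S)\lesssim L^d\chi_L^7$, as required.

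(b) Both currents are now at $\beta$, in zero field. By Lemma \ref{lem:unif}, in this part we may take $\Gamma:=\rho+L^{-d}\chi_L$. Since $\chi_L\ll L^{d/2}$,
\begin{equation}\label{eq:bubble}
\sum_{r<|z|\lesssim L}\Gamma(z)^2\lesssim r^{4-d}+o(1).
\end{equation}
We say that an estimate holds \emph{in mean} if it holds for the absolute error averaged over sites. By Lemma \ref{lem:prof}(b), $\chi=\chi_L\psi_L+o(\chi_L)$ in mean. It therefore suffices to prove that $-\kappa_4(S)\sim b\sum_y\chi(y)^4$.

\emph{Step 1: deleting a fixed set.} We claim that for each finite $C\subset\Z^d$ there is a constant $q(C)$, depending only on $C$, such that
\begin{equation}\label{eq:q}
\Delta_2(y+C)=q(C)\chi(y)^2+o(\chi_L^2)\qquad\text{in mean.}
\end{equation}
As in \eqref{eq:two}, for $u\sim v$ we have
\begin{equation}\label{eq:der}
\partial_{\beta_{uv}}\kappa_2(S)=2\,\W^{\emptyset,u\one}\big(\chi^{\cC(u)}(v)\big).
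\end{equation}
Replacing $\cC(u)$ by $\cC_R(u)$ costs $o_R(1)\chi_L^2$ in mean. To see this, apply \eqref{eq:del}. For distant sites use (F2) and \eqref{eq:bubble}, and for nearby sites use Lemmas \ref{lem:local}(a) and \ref{lem:iic}(a). Lemma \ref{lem:local} then evaluates the truncated expression. With \eqref{eq:aR}, this gives
\begin{equation}\label{eq:dbeta}
\partial_\beta\kappa_2(S)\sim a\sum_y\chi(y)^2 .
\end{equation}

Now multiply the couplings of the edges meeting $y+C$ by $z\in[0,1]$. This replaces $\W^A$ by $F\,\W^A/\W^\emptyset(F)$, where $F:=\prod z^{\n_e}$ is a product over those edges. The density $F/\W^\emptyset(F)$ is local and bounded, so the truncation is still valid. In this system, $\chi^{C'}(v)$ for a local set $C'\not\ni v$ equals $\W^{v\one}(F;E_{C'})/\W^\emptyset(F;E_{C'})$.

By Lemma \ref{lem:local}(a), the truncated right side of \eqref{eq:der} is thus a constant times $\chi(y)^2$, up to $o(\chi_L^2)$ in mean. The constant depends only on $R$, $z$, $C$ and the relative position of the edge, and it decreases in $R$. Let $R\to\infty$, sum over the edges meeting $y+C$, and integrate over $z$. This proves \eqref{eq:q}.

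\emph{Step 2: deleting a cluster.} Order the sites lexicographically, and let $C_{<y}$ be the part of $C$ that precedes $y$. Put
\[
D_y(C):=\Delta_2(C_{<y}\cup\{y\})-\Delta_2(C_{<y}).
\]
Then $0\le D_y\lesssim\chi_L^2$ and $\Delta_2(C)=\sum_{y\in C}D_y(C)$. By (F4), conditioning on $\cC(x)$, and (F1),
\begin{equation}\label{eq:k4}
-\kappa_4(S)=2\sum_{x,u}\W^{xu,\emptyset}\big(\Delta_2(\cC(x))\big)=2\sum_y\W^{y\one,y\one}\big(D_y(\cC(y))\big).
\end{equation}

We claim that
\begin{equation}\label{eq:mixed}
|D_y(C\cup\{w\})-D_y(C)|\lesssim\chi_L^2\,\Gamma(y-w).
\end{equation}
It suffices to bound the derivative of \eqref{eq:d2}, for an edge $pq$ at $y$, in the coupling of an edge at $w$. The derivatives of $\chi(p)$ and $\chi(q)$ are $O(\chi_L\Gamma(y-w))$. By (F4), the derivative of $u_4(S,S,p,q)$ lies between zero and the sum of the terms $G\,u_4$ in \eqref{eq:d4}. Each of these terms is $O(\chi_L^2\Gamma(y-w))$, because $|u_4(x_1,\dots,x_4)|\le2G(x_1,x_2)G(x_3,x_4)$ for every pairing. This proves \eqref{eq:mixed}.

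By (F1) and (F2), $\W^{y\one,y\one}(w\in\cC(y))\lesssim\chi_L^2\Gamma(y-w)$. Combine this with \eqref{eq:mixed}, \eqref{eq:bubble} and Lemmas \ref{lem:local}(a) and \ref{lem:iic}(a). It follows that replacing $\cC(y)$ by $\cC_R(y)$ in \eqref{eq:k4} costs $o_R(1)L^d\chi_L^4$. By \eqref{eq:q} and Lemma \ref{lem:local}(a),
\[
-\kappa_4(S)=(b_R+o_R(1))\sum_y\chi(y)^4,
\]
where $b_R$ depends only on $R$ and $d$. The left side does not depend on $R$, so $b_R$ converges to a finite limit $b$.

\emph{Step 3: $b>0$.} This is a second moment bound; compare \cite{LPS} for the torus. By (F1), $\beta\,\partial_\beta G(x,u)$ is the $\W^{xu,\emptyset}$-integral of the number of bridges of $\n_1+\n_2$ that carry one unit of $\n_1$ and none of $\n_2$. Every such bridge separates $x$ from $u$, so it lies on the backbone $\omega$ of $\n_1$.

Put $\nu(y,z):=\sum_{x,u}\W^{xu}(y,z\in\omega)$. By \eqref{eq:dbeta}, $\sum_y\nu(y,y)\gtrsim L^d\chi_L^2$. By (F3), $\nu(y,z)\lesssim\chi_L^2\Gamma(y-z)$. The event in (F4) occurs whenever the two backbones meet. Applying the Cauchy--Schwarz inequality to the number of common sites gives
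\[
-\kappa_4(S)\ge\frac{2\big(\sum_y\nu(y,y)^2\big)^2}{\sum_{y,z}\nu(y,z)^2}\gtrsim L^d\chi_L^4 .\qedhere
\]
\end{proof}

\section{Supplementary lemmas and proofs}\label{sec:supp}

\subsection{Proof of Lemma \ref{lem:local}}

We follow the idea in \cite{ADC} of moving a source to a site chosen from many scales. Summing over $v$ removes the need for any regularity of $f$.

Given $\varepsilon>0$ and $r$, we first construct a finitely supported function $w\ge0$ on $\{|u|>r\}$ such that
\begin{equation}\label{eq:w}
\sum_uw(u)\tau(u)=1,\qquad2\sum_{u,u'}w(u)w(u')\tau(u)\tau(u'-u)\le1+\varepsilon .
\end{equation}
Take $r=r_0<r_1<\dots<r_n$. Let $w_k$ be constant on $\{r_{k-1}<|u|\le r_k\}$ and zero elsewhere, normalized by $\sum w_k\tau=1$. Put $I_{jk}:=\sum_uw_j(u)\tau(u)(\tau*w_k)(u)$.

Let $r_k\to\infty$ with the earlier radii fixed. Since $\tau\asymp\rho$, the function $\tau*w_k$ stays bounded and tends to $1$ pointwise, while the probability measure $w_k\tau$ escapes to infinity. Hence $I_{kk}\lesssim1$, and for $j<k$ we have $I_{jk}\to1$ and $I_{kj}\to0$. So $w:=\frac1n\sum_kw_k$ satisfies \eqref{eq:w} if $n$ is large and the radii grow fast enough.

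Discard $o(L^d)$ sites $v$, so that the remaining sites are at diverging distance from the deleted sites and from $\Z^d\setminus\Lambda$. By uniqueness in (F5), the spin measure seen from these sites converges uniformly to the critical state. For a finite edge set $E$ and $F=\prod_{e\in E}z_e^{\n_e}$, with $z_e\in[0,1]$, we have
\begin{equation}\label{eq:gf}
\W^A(F)=\Big\langle\sigma_A\prod_{pq\in E}e^{-\beta(1-z_{pq})\sigma_p\sigma_q}\Big\rangle=\W^\emptyset(F)\,\av{\sigma_A}',
\end{equation}
where the prime refers to the couplings $\beta z_e$ on $E$. By the continuity theorem for generating functions, this proves the claim about $\W^\emptyset$. By the same theorem, the rest of (a) follows once we show that
\begin{equation}\label{eq:goal}
\sum_v\big|\W^{v\varphi}(F_v)-f(v)\,\bE^{0\infty}F\big|\to0,
\end{equation}
where $F_v$ is the translate of $F$ by $v$. Part (b) is then the case $z_e=0$ of \eqref{eq:gf} and \eqref{eq:goal}.

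Put $Y_v:=\sum_uw(u)1\{v\lr v+u\}$. Since $f$ is diffuse, the sum of $f(v+u)$ over the retained sites is $\|f\|_1+o(1)$ for each fixed $u$. By (F2) and \eqref{eq:w},
\[
\sum_v\W^{v\varphi,\emptyset}(Y_v)=\|f\|_1+o(1),\qquad\sum_v\W^{v\varphi,\emptyset}(Y_v^2)\le(1+\varepsilon)\|f\|_1+o(1).
\]
Thus $\sum_v\W^{v\varphi,\emptyset}(|Y_v-1|)\lesssim\sqrt\varepsilon+o(1)$. Up to this error in the sum over $v$, the product $\W^{v\varphi}(F_v)\,\W^\emptyset(F_v)$ therefore equals
\[
\W^{v\varphi,\emptyset}\big(F_v(\n_1+\n_2)\,Y_v\big)=\W^\emptyset(F_v)\sum_uw(u)\,f'(v+u)\,\W^{\{v,v+u\}}(F_v).
\]
Here we used (F1) and \eqref{eq:gf}, and $f'$ is $f$ with the reduced couplings on $v+E$.

The factor $\W^\emptyset(F_v)$ is bounded below, and $\W^{\{v,v+u\}}(F_v)\to\tau(u)\,\bE^{0u}_{\beta_c}F$. Since $u_4\le0$,
\[
0\le f(v+u)-f'(v+u)\lesssim(r^{2-d}+o(1))\sum_pf(p),
\]
where $p$ runs over the endpoints of $v+E$. Together with (F6), this shows that
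\[
\limsup_{L\to\infty}\sum_v\Big|\W^{v\varphi}(F_v)-\bE^{0\infty}F\sum_uw(u)\tau(u)f(v+u)\Big|
\]
is arbitrarily small if $\varepsilon$ is small and $r$ is large. The same holds for $F=1$, with the same $w$. The two estimates together give \eqref{eq:goal}.\qed

\subsection{Proof of Lemma \ref{lem:iic}}

(a) Since $U_R(y)$ is local, we may replace each $\bP^{0\infty}$ by $\bP^{0x}_{\beta_c}$ in a large finite volume, with $|x|\gg R$. Let $2|y|<r<R/2$, and explore the backbones from $0$. By (F3) and (F5), the probability that a backbone reaches $\partial B_R(0)$ and then returns to $B_r(0)$ is $O(r^dR^{3-d})$.

If this does not happen, every backbone site in $B_r(0)$ belongs to $\cC_R(0)$. On $U_R(y)$, the site $y$ is then connected to some $z\in\partial B_r(0)$ by edges that are uninspected in both currents. By (F1) and (F3), this has probability at most $\sum_z\tau(z-y)^2\lesssim r^{3-d}$. Let $R\to\infty$, and then $r\to\infty$.

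(b) For $\beta<\beta_c$, replace $\cC(u)$ by $\cC_R(u)$ in \eqref{eq:der} and pass to infinite volume. This gives
\[
\chi_\infty'(\beta)\le\sum_{v\sim0}\W^{\emptyset,0\one}\big(\chi^{\cC_R(0)}(v)\big).
\]
As $\beta\uparrow\beta_c$, (F6) shows that $\W^{v\one}/\chi_\infty$ converges locally to $\bP^{v\infty}$. In particular, $\chi^C(v)/\chi_\infty\to\vartheta(C-v)$. Hence $\limsup\chi_\infty'/\chi_\infty^2\le a_R$. Integrating this and comparing with \eqref{eq:a} gives $a\le a_R$.\qed

\subsection{Proof of Lemma \ref{lem:bdry}}

Reflection arguments of this kind appear in \cite{ADTW,CJN21}. Let $|y|<r$, and consider a single current with sources $0y$ in a large finite volume $V$. The weight of $\{\cC(0)=C\}$ depends on $V$ only through $Z_{V\setminus C}/Z_V$, which decreases in $V$ by the Griffiths inequality. So the two-point function of $B_r(0)$ is at least $\W^{0y}(\cC(0)\subset B_r(0))$.

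If $\cC(0)\not\subset B_r(0)$, then $0$ is connected within $B_r(0)$ to one of the $2d$ hyperplanes $\Pi=\{x_i=\pm r\}$. These are local events, so for each $\Pi$ we may let $V\uparrow\Z^d$ through sets that are symmetric about $\Pi$.

Fold the current across $\Pi$. The folded current contains a path from $y$ to $\Pi$. Exchange the two sides along such a path, chosen as a function of the folded current. As in the switching lemma, this preserves weights, and it moves the source $y$ to its mirror image $y'$. In the limit, the event for $\Pi$ thus has weight at most $\tau_\beta(y')$, where $|y'|>r$. Summing over $y$ and $\Pi$, and adding the terms with $|y|\ge r$, proves the lemma.\qed

\begin{thebibliography}{99}\small
\bibitem{A82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982).
\bibitem{ABF} M.~Aizenman, D.~Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).
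\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. \emph{Ann. of Math.} 194 (2021).
\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{ADTW} M.~Aizenman, H.~Duminil-Copin, V.~Tassion and S.~Warzel. Emergent planarity in two-dimensional Ising models with finite-range interactions. \emph{Invent. Math.} 216 (2019).
\bibitem{AF} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44 (1986).
\bibitem{BKW} B.~Berche, R.~Kenna and J.-C.~Walter. Hyperscaling above the upper critical dimension. \emph{Nucl. Phys. B} 865 (2012).
\bibitem{BZ} E.~Br\'ezin and J.~Zinn-Justin. Finite size effects in phase transitions. \emph{Nucl. Phys. B} 257 (1985).
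\bibitem{CJN21} F.~Camia, J.~Jiang and C.~M.~Newman. The effect of free boundary conditions on the Ising model in high dimensions. \emph{Probab. Theory Related Fields} 181 (2021).
\bibitem{CJN23} F.~Camia, J.~Jiang and C.~M.~Newman. Monotonicity of Ursell functions in the Ising model. \emph{Comm. Math. Phys.} 401 (2023). Erratum: arXiv:2611.09151.
\bibitem{DM} N.~Deb and S.~Mukherjee. Fluctuations in mean-field Ising models. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.
\bibitem{DP} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406 (2025).
\bibitem{LPS} Y.~Liu, R.~Panis and G.~Slade. The torus plateau for the high-dimensional Ising model. arXiv:2405.17353.
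\bibitem{LM} P.~H.~Lundow and K.~Markstr\"om. The scaling window of the 5D Ising model with free boundary conditions. \emph{Nucl. Phys. B} 911 (2016).
\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).
\bibitem{MPS} E.~Michta, J.~Park and G.~Slade. Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.
\bibitem{N75} C.~M.~Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} 41 (1975).
\bibitem{N76} C.~M.~Newman. Fourier transforms with only real zeros. \emph{Proc. Amer. Math. Soc.} 61 (1976).
\bibitem{Pan} R.~Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model. arXiv:2406.15243.
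\bibitem{Park} J.~Park. Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.
\bibitem{RGP} J.~Rudnick, G.~Gaspari and V.~Privman. Effect of boundary conditions on the critical behavior of a finite high-dimensional Ising model. \emph{Phys. Rev. B} 32 (1985).
\bibitem{Sh} S.~B.~Shlosman. Signs of the Ising model Ursell functions. \emph{Comm. Math. Phys.} 102 (1986).
\bibitem{WY} M.~Wittmann and A.~P.~Young. Finite-size scaling above the upper critical dimension. \emph{Phys. Rev. E} 90 (2014).
\end{thebibliography}

\end{document}
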